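\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{quest}{Question}

\let\eps=\varepsilon
\let\theta=\vartheta
\let\rho=\varrho
\let\phi=\varphi
\let\setminus=\smallsetminus
\let\emptyset=\varnothing
\def\PP{\mathbb P}
\def\cK{{\mathcal K}}
\def\homa{\xrightarrow{\text{hom}\,}}

\begin{document}
\title[Homomorphism thresholds for fixed chromatic number]{On the homomorphism thresholds of graphs with fixed chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homomorphism threshold of a graph $F$ is the infimum of all $\alpha$ such that the $F$-free graphs on $n$ vertices with minimum degree at least $\alpha n$ are homomorphic to $F$-free graphs of bounded order. If the target is allowed to contain $F$, one obtains the chromatic threshold, which takes only three values on the graphs of chromatic number $r\geq3$.

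We show that the homomorphism threshold behaves in the opposite way. For every $r\geq 3$ its values on the $r$-chromatic graphs are dense in $[\frac{r-3}{r-2},\frac{r-2}{r-1}]$, which is the whole range permitted by the general bounds. In particular, homomorphism thresholds are dense in $[0,1]$. The proof determines the threshold asymptotically for an explicit family of connected graphs.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
All graphs are finite and simple, and $[k]=\{1,\dots,k\}$. We write $\delta(G)$ and $\chi(G)$ for the minimum degree and the chromatic number of a graph $G=(V,E)$. For $U\subseteq V$ the set $N(U)=N_G(U)$ is the \emph{common neighbourhood} of $U$, with $N(\emptyset)=V$. If $\delta(G)\geq(1-\beta)|V|$, then
\begin{equation}\label{eq:common}
	|N(U)|\geq(1-|U|\beta)|V|\,.
\end{equation}
A graph is \emph{$F$-free} if none of its subgraphs is isomorphic to $F$. A \emph{homomorphism} from~$G$ to $H$ is a map $V(G)\to V(H)$ sending edges to edges, and $G\homa H$ means that there is one. The \emph{girth} of a hypergraph is half the length of a shortest cycle in its incidence graph.

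\subsection{Chromatic thresholds of graphs}
The \emph{chromatic threshold} $\delta_\chi(F)$ is the infimum of all $\alpha$ for which the $F$-free graphs $G$ with $\delta(G)\geq\alpha|V(G)|$ have bounded chromatic number. Its study goes back to Erd\H os and Simonovits~\cite{ES73}. A construction of Hajnal given there and a theorem of Thomassen~\cite{T02} yield $\delta_\chi(K_3)=1/3$. Goddard and Lyle~\cite{GL} and Nikiforov~\cite{N} settled all cliques, and Thomassen~\cite{T07} proved that the threshold vanishes for odd cycles of length at least five. Finally, Allen, B\"ottcher, Griffiths, Kohayakawa, and Morris~\cite{ABGKM} determined $\delta_\chi(F)$ for every graph. They found that
\begin{equation}\label{eq:ABGKM}
	\delta_\chi(F)\in\Big\{\frac{r-3}{r-2},\ \frac{2r-5}{2r-3},\ \frac{r-2}{r-1}\Big\}
	\qquad\text{whenever }\chi(F)=r\geq 3\,.
\end{equation}

\subsection{Homomorphism thresholds of graphs}
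A question of Thomassen~\cite{T02} leads to a finer parameter. The \emph{homomorphism threshold} $\delta_{\hom}(F)$ is the infimum of all~$\alpha$ for which there is an integer $L$ such that every $F$-free graph $G$ with $\delta(G)\geq\alpha|V(G)|$ is homomorphic to an $F$-free graph on at most $L$ vertices. For $\chi(F)=r\geq3$ it follows from~\eqref{eq:ABGKM} and the Erd\H os--Stone theorem~\cite{ESt} that
\begin{equation}\label{eq:range}
	\frac{r-3}{r-2}\leq\delta_\chi(F)\leq\delta_{\hom}(F)\leq\frac{r-2}{r-1}\,.
\end{equation}

\L uczak~\cite{L} (for $r=3$) and Goddard and Lyle~\cite{GL} showed $\delta_{\hom}(K_r)=\frac{2r-5}{2r-3}$. Oberkampf and Schacht~\cite{OS} found a probabilistic proof and asked for the thresholds of other graphs, in particular of odd cycles. The variant in which all short odd cycles are forbidden was solved by Letzter and Snyder~\cite{LS} and by Ebsen and Schacht~\cite{EbS}. For a single odd cycle of length $\ell\geq5$ we have $0<\delta_{\hom}(C_\ell)<1/\ell$ by results of Sankar~\cite{S} and of Wang, Wang, and Xu~\cite{WWX}. Exact values for some graphs other than cliques were obtained by Huang, Rong, and Shangguan~\cite{HRS}.

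In view of~\eqref{eq:ABGKM} one would like to know which numbers occur as homomorphism thresholds. The closest earlier work is due to Gishboliner, Huang, and Liu~\cite{GHL} (see also the survey~\cite{HL}). They proved $\delta_{\hom}(K_{1,s,t})\geq s/(1+s+t)$ for $s\leq t$, with equality if $t-s\leq\sqrt s/2$ and $3s\geq2t+2$. They also showed that the upper bound in~\eqref{eq:range} is an accumulation point of the thresholds of $r$-chromatic graphs. Our main result says that the same is true for every point of the interval.

\begin{thm}\label{thm:main}
For every integer $r\geq3$ the closure of $\{\delta_{\hom}(F)\colon\chi(F)=r\}$ is
\[
	\Big[\frac{r-3}{r-2},\ \frac{r-2}{r-1}\Big]\,.
\]
In particular, the homomorphism thresholds of graphs are dense in $[0,1]$.
\end{thm}

The graphs we use are explicit. Given integers $k\geq1$ and $t\geq s\geq2$, take sets $X$ and~$Y$ with
\[
	|Y|=s\,,\qquad |X|=\max\{s,t-s\}\,,\qquad\text{and}\qquad|X\cup Y|=t\,,
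\]
so that $|X\cap Y|=\max\{0,2s-t\}$. Take further sets $C_1,\dots,C_k$ of size $s$ and $D_1,\dots,D_k$ of size two, disjoint from each other and from $X\cup Y$, and put $C=C_1\cup\dots\cup C_k$. The graph $F_k(s,t)$ arises from the complete $(k+1)$-partite graph with classes
\[
	X\cup Y,\quad C_1\cup D_1,\quad\dots,\quad C_k\cup D_k
\]
in three steps.
\begin{enumerate}[label=(\roman*)]
\item Delete all edges between $Y\setminus X$ and $C$.
\item Add a new vertex $x$ and join it to $C\cup Y$.
\item If $t\geq2s$, add another vertex $x'$ and join it to $C$ and to one vertex of $Y$.
\end{enumerate}
This graph is connected and $(k+2)$-colourable. In a colouring with $k+1$ colours the sets $X,C_1,\dots,C_k$ would be monochromatic in distinct colours. Then $D_j$ would have the colour of $C_j$, the set $Y$ would have the colour of $X$, and no colour would remain for $x$. Hence $\chi(F_k(s,t))=k+2$.

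\begin{thm}\label{thm:limit}
For every integer $k\geq1$ and every real $a>1$ we have
\[
	\lim_{s\to\infty}\delta_{\hom}\big(F_k(s,\lceil as\rceil)\big)=1-\frac{a}{1+ka}\,.
\]
\end{thm}

For $k=r-2$ the right-hand side runs through the interior of the interval in Theorem~\ref{thm:main}. Therefore, that theorem follows from~\eqref{eq:range} and Theorem~\ref{thm:limit}.

Our method requires $s$ to be large, and it does not determine the threshold of any odd cycle. It also leaves open which points of the interval are attained. We shall see in Proposition~\ref{prop:positive} that the left endpoint is not attained for $r=3$.

\begin{quest}
Is every rational number in $(0,1)$ the homomorphism threshold of a graph?
\end{quest}

\begin{quest}
For $r\geq4$, is there an $r$-chromatic graph $F$ with $\delta_{\hom}(F)=\frac{r-3}{r-2}$?
\end{quest}

\section{Preliminary observations}

For the lower bound we spread out some edges of a graph in a way that small homomorphic images cannot detect. The following is a variant of the sparse incomparability theorem of Ne\v set\v ril and Zhu~\cite{NZ}, which was applied to homomorphism thresholds in~\cite{WWX}. Here prescribed pieces of the graph are kept intact.

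\begin{prop}\label{prop:lift}
Let $T$ be a graph with a vertex partition $(Q_i)_{i\in I}$ and let $g$ and $L$ be positive integers. There are a finite set $Z$ and a graph $W$ on $V(T)\times Z$ with the following properties, where the sets $Q_i\times\{z\}$ are called \emph{blocks}.
\begin{enumerate}[label=\upshape(W\arabic*)]
\item\label{W1} The projection to $V(T)$ is a homomorphism, and every edge inside a set $Q_i\times Z$ lies in a block.
\item\label{W2} Every cycle of length at most $g$ lies in a block.
\item\label{W3} If $W\homa H$ and $|V(H)|\leq L$, then $T\homa H$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v_1v_1',\dots,v_ev_e'$ be the edges of $T$ between different classes. We may assume $e\geq1$. By a theorem of Erd\H os and Hajnal~\cite{EH} there is a $2e$-uniform hypergraph of girth larger than $\max\{g,2\}$ such that every colouring of its vertex set $Z$ with $L^{|V(T)|}$ colours has a monochromatic hyperedge. Put a copy of $T[Q_i]$ on each block $Q_i\times\{z\}$. For every hyperedge fix an enumeration $z_1,z_1',\dots,z_e,z_e'$ and insert the \emph{cross edges} $(v_j,z_j)(v_j',z_j')$ for $j\in[e]$. Clearly, \ref{W1} holds.

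Different cross edges project to different pairs in $Z$. Hence a cycle of length at most $g$ containing a cross edge yields a cycle of length at most $g$ formed by such pairs. Consecutive pairs on it come from different hyperedges, since each hyperedge contributes a matching. This gives a closed non-backtracking walk of length at most~$2g$ in the incidence graph, which is impossible. So~\ref{W2} holds.

Given a homomorphism $\phi$ from $W$ to $H$, colour $z\in Z$ by the map $v\mapsto\phi(v,z)$. The colour of a monochromatic hyperedge is a homomorphism from $T$ to $H$.
\end{proof}

The other three observations serve the upper bound. In the first two we parametrise the minimum degree by a real $b\geq1$ and set
\begin{equation}\label{eq:beta}
	\beta=\frac{b}{1+kb}\,,\qquad\text{so that}\qquad 1-k\beta=\frac1{1+kb}\,.
\end{equation}
We start with a fractional covering by copies of $K_k$. For a function $p$ on the vertices of a graph and a vertex set $K$ we write $p(K)=\prod_{i\in K}p(i)$.

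\begin{prop}\label{prop:cover}
Let $R$ be a graph on $[\ell]$ with $\delta(R)\geq(1-\beta)\ell$ and let $\cK$ be the set of its cliques on $k$ vertices. Let $(p_v)_{v\in V}$ be a finite family of functions $p_v\colon[\ell]\to[0,1]$ with $\sum_ip_v(i)\geq(1-\beta)\ell$. Then there are weights $w_K\geq0$ such that
\[
	\sum_{K\in\cK}w_K=k+b\qquad\text{and}\qquad\sum_{K\in\cK}w_Kp_v(K)\geq1\quad\text{for all }v\in V\,.
\]
\end{prop}

\begin{proof}
By the minimax theorem it suffices to find, for every probability distribution on~$V$, some $K\in\cK$ for which the expectation of $p_v(K)$ is at least $1/(k+b)$. Choose~$v$ from this distribution and form $S\subseteq[\ell]$ by including each $i$ independently with probability~$p_v(i)$. We have to show that
\[
	\mu=\max_{K\in\cK}\PP(K\subseteq S)\geq\frac1{k+b}\,.
\]

The function $f(i)=\PP(i\notin S)$ has average at most $\beta$. For $j=1,\dots,k+1$ let $i_j$ minimise $f$ on $N_j=N(\{i_1,\dots,i_{j-1}\})$. By~\eqref{eq:common} we have $|N_j|\geq(1-(j-1)\beta)\ell>0$. Put $f_0=0$ and $f_j=f(i_j)$. The sets $N_j$ are nested, the sequence $(f_j)$ is non-decreasing, and $f\geq f_j$ on $N_j$. Therefore,
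\[
	\beta\geq\sum_{j=1}^{k+1}(f_j-f_{j-1})\big(1-(j-1)\beta\big)=\beta\sum_{j=1}^kf_j+(1-k\beta)f_{k+1}\,.
\]
The union bound gives $f_1+\dots+f_k\geq1-\mu$. Moreover, the number of vertices of the clique $\{i_1,\dots,i_{k+1}\}$ outside $S$ plus the number of its $k$-element subsets inside $S$ is always at least two. Taking expectations we get $f_1+\dots+f_{k+1}\geq2-(k+1)\mu$. Multiplying the last display by $1+kb$ now yields
\[
	b\geq(b-1)\sum_{j=1}^kf_j+\sum_{j=1}^{k+1}f_j\geq b+1-(k+b)\mu\,.\qedhere
\]
\end{proof}

The next observation concerns $b<2$, that is, minimum degrees above $\delta_{\hom}(K_{k+2})$. Like the bound on common neighbourhoods in~\cite[Proposition~2.1]{OS}, it exploits that two large sets avoiding the same set $N(\{d_1,\dots,d_k\})$ must overlap.

\begin{prop}\label{prop:overlap}
Let $1\leq b<2$ and $\xi=\frac{2-b}{1+kb}$. Let $G$ be a graph on $n$ vertices with $\delta(G)\geq(1-\beta)n$, let $d_1,\dots,d_k$ be vertices, and let $\Gamma$ be a set of at least $(1-\beta)n$ vertices. Suppose that $P_0=N(\{d_1,\dots,d_k\})$ is disjoint from $\Gamma$ and that
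\[
	P_j=\Gamma\cap N(\{d_i\colon i\neq j\})
\]
is independent for every $j\in[k]$. Then there is a probability distribution on the cliques $(z,c_1,\dots,c_k)\in P_0\times\dots\times P_k$ such that
\begin{enumerate}[label=\upshape(\roman*)]
\item every clique has probability at most $(\xi n)^{-k-1}$, and
\item $\PP(c_1,\dots,c_k\in\Gamma')\geq2-b$ for every $\Gamma'\subseteq V(G)\setminus P_0$ with $|\Gamma'|\geq(1-\beta)n$.
\end{enumerate}
\end{prop}

\begin{proof}
Number the sets $\Gamma,N(d_1),\dots,N(d_k)$ from $0$ to $k$. Each of them misses at most $\beta n$ vertices and their intersection is empty. So $P_j$ consists of the vertices missed by the $j$-th set only. In particular, $P_0,\dots,P_k$ are disjoint and $e_j=\beta-|P_j|/n$ is non-negative. All other vertices are missed at least twice, whence $2n-\sum_j|P_j|\leq(k+1)\beta n$. With $\theta=(k+1)\beta-1$, this and~\eqref{eq:common} give
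\[
	e_0+\dots+e_k\leq2\theta\qquad\text{and}\qquad e_0\leq\theta\,.
\]
Note that $\theta=\frac{b-1}{1+kb}$ and $\beta-2\theta=\xi$.

For $j\in[k]$ the set $P_j$ is independent, so each of its vertices has at most $e_jn$ non-neighbours outside $P_j$. For $j=1,\dots,k$ choose $c_j$ uniformly from $P_j\cap N(\{c_1,\dots,c_{j-1}\})$. The number of choices is at least
\[
	(\beta-e_1-\dots-e_j)n\geq(\xi+e_0)n\,.
\]
Then choose $z$ uniformly from $P_0\cap N(\{c_1,\dots,c_k\})$, a set of size at least $(\beta-2\theta)n=\xi n$. This proves~(i). A set $\Gamma'$ as in~(ii) misses at most $e_0n$ vertices of $P_1\cup\dots\cup P_k$. Hence the probability that it misses some $c_j$ is at most
\[
	\frac{e_0}{\xi+e_0}\leq\frac{\theta}{\xi+\theta}=b-1\,.\qedhere
\]
\end{proof}

Finally, we describe how $F_k(s,t)$ will be found in a graph $G$. A \emph{frame} is a tuple $(c_1,\dots,c_k,d_1,\dots,d_k,z)$ of vertices such that $z$ is adjacent to all other entries and, for $i\neq j$, both $c_i$ and $d_i$ are adjacent to $c_j$ and $d_j$. A \emph{root} consists of a vertex $x$, a set~$Y$ of $s$ neighbours of $x$, and a set $Y'$, where
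\begin{itemize}
\item for $t<2s$ we require $Y'\subseteq Y$ and $|Y'|=2s-t$, and
\item for $t\geq2s$ we require $Y'=\{x'\}$ for a vertex $x'\notin Y\cup\{x\}$ with a neighbour in~$Y$.
\end{itemize}
A frame \emph{extends} this root if $c_1,\dots,c_k\in N(\{x\}\cup Y')$ and $d_1,\dots,d_k\in N(Y)$.

\begin{prop}\label{prop:frames}
For all $k$, $s$, $t$, and $\lambda>0$ the following holds for sufficiently large~$n$. If some root in a graph $G$ on $n$ vertices is extended by at least $\lambda n^{2k+1}$ frames, then $F_k(s,t)\subseteq G$.
\end{prop}

\begin{proof}
Let $h$ be the order of $F_k(s,t)$. By a theorem of Erd\H os~\cite{E}, for large $n$ every subset of $V(G)^{2k+1}$ of density at least $\lambda$ contains a product of $2k+1$ sets of size $h$. Apply this to the frames extending the root. From the factors we greedily select disjoint sets $C_1,\dots,C_k$, $D_1,\dots,D_k$, and $X\setminus Y$ of the required sizes which avoid the root. Together with the root they span $F_k(s,t)$, where $X\cap Y=Y'$ if $t<2s$.
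\end{proof}

\section{Proof of the main result}

Fix $k\geq1$ and $a>1$. Throughout, $s$ is large, $t=\lceil as\rceil$, $F=F_k(s,t)$, and
\[
	h=|V(F)|=(k+a)s+O(1)\,.
\]
Note that $h>(k+a)s$ and that $t<2s$ holds exactly if $a<2$.

Both bounds in Theorem~\ref{thm:limit} come from the fact that $K_h$ contains $F$, while $K_{h-1}$ does not. Below the claimed threshold we construct $F$-free graphs all of whose small homomorphic images contain $K_h$. Above it we colour every large $F$-free graph with $h-1$ colours. (For odd cycles the target $K_{h-1}$ was used in~\cite{LS,WWX}.) Roughly speaking, $F$-freeness allows only $s$ neighbours of a vertex to be attached to the same copy of $K_k$, among the copies lying in the regions where the vertex itself has many neighbours. So each unit of weight in Proposition~\ref{prop:cover} costs about $s$ colours, and $(k+b)s$ is less than~$h$ when $b<a$.

\subsection{The lower bound}
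Let $s\geq3k+4$ and set
\[
	m=s-1\,,\qquad q=h-(k-1)m\,,\qquad\text{and}\qquad p=\lfloor q/(2m)\rfloor\geq1\,.
\]
If $t<2s$, then $q=s+t+3k<4m$ and so $p=1$. We shall prove
\begin{equation}\label{eq:lower}
	\delta_{\hom}(F)\geq1-\frac{q-m}{m+k(q-m)}\,.
\end{equation}
Since $(q-m)/m\to a$, this yields the lower bound in Theorem~\ref{thm:limit}.

\begin{proof}[Proof of~\eqref{eq:lower}]
Let $J$ consist of a matching with $p$ edges and of $k-1$ further vertices adjacent to all others. The partner of a matched vertex $i$ is denoted by $i'$. Every $K_{k+1}$ in $J$ consists of a matching edge and all unmatched vertices. Consequently, any $k$ vertices of such a clique have exactly one common neighbour.

Partition $V(K_h)$ into sets $Q_i$, $i\in V(J)$, with $|Q_i|=m$ for unmatched $i$ and $m\leq|Q_i|\leq2m$ for matched $i$. This is possible as $2pm\leq q\leq4pm$. Given $L$, let $W$ be the graph provided by Proposition~\ref{prop:lift} for $T=K_h$ and $g=4$, and put $W_i=Q_i\times Z$.

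For a large integer $n_1$ we add disjoint independent sets $U_i$, $i\in V(J)$, of size $|Q_{i'}|n_1$ if~$i$ is matched and $(q-m)n_1$ otherwise. Let $U$ be their union. For every edge $ij$ of~$J$ join~$U_i$ completely to $U_j$. If $ij$ is not a matching edge, also join $U_i$ completely to $W_j$ and~$U_j$ completely to $W_i$. For matched $i$ order $Q_i$ cyclically, and for each of the $|Q_i|$ starting points join $n_1$ new vertices of $U_{i'}$ to $I\times Z$, where $I$ is the interval of length $m$ starting there. Then every vertex of $W_i$ has $mn_1$ neighbours in $U_{i'}$, and every vertex of~$U_{i'}$ has $m$ neighbours in each block of $W_i$.

The resulting graph $G$ satisfies
\[
	|V(G)|=\big(m+k(q-m)\big)n_1+|V(W)|\qquad\text{and}\qquad\delta(G)\geq\big(m+(k-1)(q-m)\big)n_1\,.
\]
By~\ref{W3}, every graph on at most $L$ vertices to which $G$ is homomorphic contains~$K_h$ and hence $F$. Since $L$ and $n_1$ are arbitrary, it remains to show that $G$ is $F$-free.

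Write $S_i=U_i\cup W_i$ and call a set of vertices \emph{thin} if it avoids $U$. We use three properties of $G$.
\begin{enumerate}[label=(\alph*)]
\item\label{a} If a vertex of $U_i$ has a neighbour in $S_j$, then $ij\in E(J)$. Every edge inside $S_i$ lies in a block.
\item\label{b} If two thin sets of size at least two are completely joined, then they lie in one block. A vertex of $W$ with two neighbours in a block belongs to that block.
\item\label{c} No $s$ vertices of one block have common neighbours in $k$ different sets $U_j$.
\end{enumerate}
Property~\ref{a} is clear from the construction and~\ref{W1}, and~\ref{b} follows from~\ref{W2} because the blocks are cliques. For~\ref{c} observe that a block with at least $s$ vertices lies in some~$W_i$ with $i$ matched. Only $k$ sets $U_j$ send edges to $W_i$. One of them is $U_{i'}$, whose vertices have just $s-1$ neighbours in the block.

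Assume now that $F\subseteq G$ and put $C_0=X$. Blocks have fewer than $2s$ vertices, so by~\ref{b} at most one of $C_0,\dots,C_k$ is thin. Choose $c_j\in C_j$, from $U$ whenever possible. By~\ref{a} the indices of the sets $S_i$ containing $c_0,\dots,c_k$ form a $K_{k+1}$ in $J$. We name them so that $c_j\in S_j$ for $j=0,\dots,k$. The uniqueness of common neighbours in $J$ has the following consequence.
\begin{enumerate}[label=(\alph*),start=4]
\item\label{d} Let $0\leq j\leq k$. Suppose that $v$ has a neighbour $v_i\in S_i$ for each $i\in\{0,\dots,k\}\setminus\{j\}$ and that each edge $vv_i$ has an end in $U$. Then $v\in S_j$.
\end{enumerate}
If $C_l$ is thin, then $C_l\subseteq S_l$ by~\ref{d}, and by~\ref{c} it does not lie in a block. Hence~\ref{a} and~\ref{b} imply one more property.
\begin{enumerate}[label=(\alph*),start=5]
\item\label{e} If $C_l$ is thin, then it has no common neighbour in $S_l$ and at most one in $W$.
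\end{enumerate}
Since $x$ is joined to $C_1,\dots,C_k$, we infer from~\ref{a} and~\ref{e} that
\begin{equation}\label{eq:xnot}
	x\notin S_1\cup\dots\cup S_k\,.
\end{equation}

Next choose $d_j\in D_j$, again from $U$ whenever possible. If $D_j$ is thin, then by~\ref{e} no~$C_l$ with $l\neq j$ is thin. So in any case~\ref{d} shows $d_j\in S_j$. In view of~\ref{b}, at most one of $D_1,\dots,D_k$ is thin.

Suppose first that $D_l$ is thin. If $Y$ is thin as well, then $Y\cup D_l$ lies in a block of $S_l$. By~\ref{b} and~\eqref{eq:xnot} we have $x\in U$, and so $x\in U_0$ by~\ref{d}. Now $x$ and the vertices $d_j$ with $j\neq l$ are common neighbours of $Y$ which violate~\ref{c}. If, on the other hand, $Y$ contains a vertex $y\in U$, then $y\in U_0$ by~\ref{d}. The vertex $x$ is adjacent to $y$ and to $c_j\in U_j$ for all $j\in[k]\setminus\{l\}$. Thus~\ref{d} yields $x\in S_l$, contrary to~\eqref{eq:xnot}.

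Therefore no $D_j$ is thin. Then $Y\subseteq S_0$ by~\ref{d}, and by~\ref{c} the set $Y$ does not lie in a block. It follows from~\ref{a} that $x\notin S_0$. For $t<2s$ this contradicts~\eqref{eq:xnot}, because $p=1$ and $V(G)=S_0\cup\dots\cup S_k$. For $t\geq2s$ we deduce from $x\notin S_0$ and~\ref{d} that $x$ lies in $W$ and that $C_l$ is thin for some $l\in[k]$. Now~\ref{e} forces $x'\in U$, and~\ref{d} gives $x'\in U_0$. But~$x'$ has a neighbour in $Y\subseteq S_0$, which contradicts~\ref{a}.
\end{proof}

\subsection{The upper bound}
The following proposition completes the proof of Theorem~\ref{thm:limit}. Indeed, it provides the $F$-free target $K_{h-1}$ for large graphs, and the remaining graphs serve as their own targets. Hence $\delta_{\hom}(F)\leq1-\gamma$ for all $s\geq s_0$.

\begin{prop}\label{prop:upper}
For every positive $\gamma<\frac a{1+ka}$ there is some $s_0$ such that for all $s\geq s_0$ the following holds for sufficiently large $n$. Every $F$-free graph $G=(V,E)$ on $n$ vertices with $\delta(G)\geq(1-\gamma)n$ satisfies $\chi(G)<h$.
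\end{prop}

\begin{proof}
Choose $b\in(1,a)$ such that the number $\beta$ from~\eqref{eq:beta} exceeds $\gamma$. Then choose $\eta$, $\rho\in(0,1)$ with
\begin{equation}\label{eq:const}
	(1+\eta)(k+b)<k+a\quad\text{and}\quad\gamma+3\rho\leq\beta\,,\qquad\text{and set}\quad\zeta=\eta\rho^k/8\,.
\end{equation}
Let $\eps\in(0,\rho)$ be sufficiently small in terms of these constants.

We use the degree form of Szemer\'edi's regularity lemma~\cite[Theorem~1.10]{KS}. It provides a constant $M=M(\eps)$, a partition $V=V_0\cup V_1\cup\dots\cup V_\ell$ with $\ell\leq M$, $|V_0|\leq\eps n$, and $|V_1|=\dots=|V_\ell|$, and a spanning subgraph $G'\subseteq G$ in which every vertex has lost at most $(\rho+\eps)n$ neighbours. In $G'$ the sets $V_1,\dots,V_\ell$ are independent, and any two of them form an $\eps$-regular pair of density $0$ or more than $\rho$. It is important that $M$ does not depend on $s$. We take $s$ large in terms of all constants so far, and~$n$ large in terms of $s$. The constants implicit in $\Omega(\cdot)$ may depend on everything except~$n$ and~$G$.

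Let $G_0=G'-V_0$ and $n_0=n-|V_0|$, and let $R$ be the graph on $[\ell]$ whose edges are the pairs of positive density. Similarly as in~\cite{L,ABGKM}, we record how each vertex is attached to the partition. For $v\in V$ and $i\in[\ell]$ let $p_v(i)=|N_G(v)\cap V_i|/|V_i|$ if this ratio is at least $\rho$, and $p_v(i)=0$ otherwise. Set
\[
	\Gamma(v)=\bigcup_{i\colon p_v(i)>0}N_G(v)\cap V_i\,.
\]
By~\eqref{eq:const} both $\delta(G_0)$ and $|\Gamma(v)|$ are at least $(1-\beta)n_0$. Hence Proposition~\ref{prop:cover} applies to $R$ and $(p_v)_{v\in V}$, and we fix the weights $(w_K)_{K\in\cK}$ it provides. Note that $|\cK|\leq M^k$ and that $p_v(K)\geq\rho^k$ whenever $K\in\cK$ and $p_v(K)>0$.

We need the counting lemma for regular pairs in the following standard form. Let $\psi$ be a homomorphism from a graph $H$ on at most $2k+1$ vertices to $R$. Then there are $\Omega(n^{|V(H)|})$ homomorphisms $\phi$ from $H$ to $G_0$ with $\phi(u)\in V_{\psi(u)}$ for all $u$. A uniformly random one satisfies, for all sets $A_u\subseteq V_{\psi(u)}$,
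\begin{equation}\label{eq:count}
	\bigg|\PP\big(\phi(u)\in A_u\text{ for all }u\big)-\prod_{u}\frac{|A_u|}{|V_{\psi(u)}|}\bigg|\leq\eps'\,,
\end{equation}
where $\eps'$ tends to zero with $\eps$ for fixed $k$ and $\rho$.

The assumption that $G$ is $F$-free enters only through the next claim.

\begin{claim}\label{claim:degree}
For every $K\in\cK$ there are sets $A_K(y)\subseteq N_G(y)$, $y\in V$, of size at most $1/\zeta$ such that every $x\in V$ with $p_x(K)>0$ satisfies
\begin{equation}\label{eq:degree}
	\sum_{y\in N_G(x)\colon x\notin A_K(y)}p_y(K)\leq(1+\eta)s\,.
\end{equation}
\end{claim}

We first deduce the proposition from it. Let every vertex $v\in V$ independently choose a clique $K\in\cK$ with probability proportional to $w_Kp_v(K)$. By Proposition~\ref{prop:cover} this probability is at most $w_Kp_v(K)$. Call an edge $xy$ of $G$ \emph{$K$-ordinary} if $p_x(K)$ and~$p_y(K)$ are positive, $x\notin A_K(y)$, and $y\notin A_K(x)$. By~\eqref{eq:degree} every vertex $x$ has at most $\Delta=2s/\rho^k$ neighbours along $K$-ordinary edges, and the expected number of those choosing $K$ is at most $(1+\eta)w_Ks$. By Hoeffding's inequality the event that more than
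\[
	(1+\eta)w_Ks+s^{2/3}
\]
of them choose $K$ has probability at most $\exp(-2s^{4/3}/\Delta)=\exp(-\rho^ks^{1/3})$. Each such event depends on the choices of at most $\Delta$ vertices, and each choice affects at most $M^k\Delta$ events. As $s$ is large,
\[
	\exp(1-\rho^ks^{1/3})\cdot(M^k\Delta^2+1)\leq1\,,
\]
so by the Lov\'asz local lemma (see~\cite{AS}) there is an outcome avoiding all these events.

For this outcome let $V_K$ be the set of vertices which chose $K$. A set $S\subseteq V_K$ spans at most $|S|/\zeta$ edges that are not $K$-ordinary. Hence every subgraph of $G[V_K]$ has average degree at most $(1+\eta)w_Ks+s^{2/3}+2/\zeta$. Colouring the sets $V_K$ greedily with disjoint sets of colours, we obtain from~\eqref{eq:const} that
\[
	\chi(G)\leq(1+\eta)(k+b)s+M^k\big(s^{2/3}+2/\zeta+1\big)<(k+a)s<h\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:degree}]
We may assume $K=[k]$. Equip $V_1\times\dots\times V_k$ with the uniform probability measure. For $v\in V$ the box
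\[
	B(v)=\prod_{j=1}^k\big(\Gamma(v)\cap V_j\big)
\]
has measure $p_v(K)$. We construct $A_K(y)$ greedily. As long as $y$ has a neighbour whose box increases the measure of the union of the boxes selected so far by at least $\zeta$, we add such a neighbour to $A_K(y)$. Clearly, $|A_K(y)|\leq1/\zeta$.

Suppose that~\eqref{eq:degree} fails for some $x$ with $p_x(K)>0$. Then there is a set $S$ of at most $2s/\rho^k+1$ neighbours $y$ of $x$, all with $x\notin A_K(y)$ and $p_y(K)\geq\rho^k$, such that $\sum_{y\in S}p_y(K)>(1+\eta)s$. As $s$ is large, we have
\begin{equation}\label{eq:S}
	\Big(1-\frac\eta4\Big)\sum_{y\in S}p_y(K)\geq s+1\,.
\end{equation}
We shall find a root which is extended by $\Omega(n^{2k+1})$ frames. By Proposition~\ref{prop:frames} this contradicts the $F$-freeness of $G$.

\medskip
\noindent\emph{First case: $a\geq2$.}
By~\eqref{eq:common} the clique $K$ has a common neighbour $i$ in $R$. Choose uniformly at random a frame of $G_0$ with $c_j$, $d_j\in V_j$ for $j\in[k]$ and $z\in V_i$, and write $c=(c_1,\dots,c_k)$ and $d=(d_1,\dots,d_k)$. For $y\in S$ the vertex $x$ was not added to $A_K(y)$, so
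\[
	B_y=B(x)\cap\bigcup_{x'\in A_K(y)}B(x')
\]
has measure at least $p_x(K)-\zeta\geq(1-\eta/8)p_x(K)$. This set is a disjoint union of at most $2^{k/\zeta}$ boxes. We apply~\eqref{eq:count} to each of them. Since $p_x(K)$, $p_y(K)\geq\rho^k$ and $\eps$ is small, we get
\[
	\PP\big(c\in B_y\text{ and }d\in B(y)\bigm|c\in B(x)\big)\geq\Big(1-\frac\eta4\Big)p_y(K)\,.
\]
By~\eqref{eq:S} it follows that, with conditional probability at least $1/|S|$, there are $s+1$ vertices $y\in S$ with $c\in B_y$ and $d\in B(y)$. So this happens for $\Omega(n^{2k+1})$ frames.

Consider one such frame and let $y_0$ be one of these $s+1$ vertices. There is some $x'\in A_K(y_0)$ with $c\in B(x')$, and $x'\neq x$. Select a set $Y$ of $s$ of the $s+1$ vertices with $y_0\in Y$ and $x'\notin Y$. Then the frame extends the root $(x,Y,\{x'\})$. The number of roots arising in this way is bounded independently of $n$, so one of them is extended by $\Omega(n^{2k+1})$ frames.

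\medskip
\noindent\emph{Second case: $a<2$.}
Here $F-x$ is $(k+1)$-partite. This implies that
\begin{equation}\label{eq:support}
	\text{for no $v\in V$ does $\{i\colon p_v(i)>0\}$ contain a $K_{k+1}$ of $R$.}
\end{equation}
Otherwise $N_G(v)$ would contain $\Omega(n^{k+1})$ copies of $K_{k+1}$ by~\eqref{eq:count}. By the theorem of Erd\H os used in Proposition~\ref{prop:frames}, it would then contain a complete $(k+1)$-partite graph with classes of size $h$, and $G$ would contain $F$.

Choose a clique $d=(d_1,\dots,d_k)\in V_1\times\dots\times V_k$ of $G_0$ uniformly at random. By~\eqref{eq:count} we have $\PP(d\in B(y))\geq(1-\eta/4)p_y(K)$ for all $y\in S$. As before, \eqref{eq:S} and the pigeonhole principle yield a set $Y\subseteq S$ of size $s$ and $\Omega(n^k)$ cliques $d$ which lie in $B(y)$ for every $y\in Y$.

Fix one of these cliques and define $P_0,\dots,P_k$ as in Proposition~\ref{prop:overlap}, for the graph $G_0$ and $\Gamma=\Gamma(x)$. For every $v\in Y\cup\{x\}$ we have $p_v(K)>0$, so~\eqref{eq:support} shows that $\Gamma(v)$ is disjoint from $P_0$. An edge of $G_0$ inside $P_j$, where $j\in[k]$, would form a $K_{k+1}$ with the vertices $d_i$, $i\neq j$, and violate~\eqref{eq:support} for $v=x$. Since $b<a<2$, Proposition~\ref{prop:overlap} applies, and part~(ii) holds for all sets $\Gamma'=\Gamma(y)$ with $y\in Y$.

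Thus, for the random clique $(z,c_1,\dots,c_k)$ given there, the expected number of vertices of $Y$ adjacent to all of $c_1,\dots,c_k$ is at least $(2-b)s\geq2s-t$. With probability at least $1/s$ there are $2s-t$ such vertices. By part~(i) this accounts for $\Omega(n^{k+1})$ cliques. Each of them forms a frame with $d$, and this frame extends a root $(x,Y,Y')$ with $Y'\subseteq Y$. Summing over $d$ and taking the most frequent $Y'$, we find a root which is extended by $\Omega(n^{2k+1})$ frames.
\end{proof}

We remark that for $t\geq2s$ the graph $F_k(s,t)$ is contained in $F_k(s',\lceil as'\rceil)$ for all $a\geq2$ and $s'\geq t$. Hence Proposition~\ref{prop:upper} and~\eqref{eq:range} show that its chromatic threshold is~$\frac{r-3}{r-2}$, where $r=k+2$. So the graphs with the smallest chromatic threshold in~\eqref{eq:ABGKM} already have homomorphism thresholds arbitrarily close to every point of $[\frac{r-3}{r-2},\frac{2r-5}{2r-3}]$. For $r=3$ these graphs are subgraphs of blow-ups of the pentagon.

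Finally, we show that passing to the closure in Theorem~\ref{thm:main} is necessary for $r=3$. The following extends Sankar's theorem~\cite{S} from odd cycles to all non-bipartite graphs. It combines the construction from~\cite{WWX} (see also~\cite{BSTW}) with a theorem of Ne\v set\v ril and R\"odl.

\begin{prop}\label{prop:positive}
Every non-bipartite graph $F$ satisfies $\delta_{\hom}(F)>0$.
\end{prop}

\begin{proof}
Let $g$ be the length of a shortest odd cycle of $F$. By~\cite{NR} there is a $|V(F)|$-uniform hypergraph of girth larger than $g$ such that every vertex colouring, with any number of colours, is constant or injective on some hyperedge. Put a copy of $F$ on each hyperedge. The resulting graph $T$ has no odd cycle shorter than $g$. A homomorphism from $T$ to a graph $H$ is not constant on any hyperedge, and so $F\subseteq H$.

Given $L$, apply Proposition~\ref{prop:lift} to $T$ with the partition into singletons. For each $v\in V(T)$ add to $W$ a new copy of $K_{n,n}$ and join one of its classes completely to $\{v\}\times Z$. The graph $G$ obtained has minimum degree at least $n$ and $2|V(T)|n+|V(W)|$ vertices, and by~\ref{W3} it is not homomorphic to any $F$-free graph on at most $L$ vertices.

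Moreover, $G$ maps to $T$ with a pendant path attached to every vertex. An odd cycle of length at most $g$ in $G$ must leave $W$ by~\ref{W2}, so its image enters a pendant path. Omitting these excursions leaves a closed odd walk of length at most $g-2$ in $T$, which is impossible. Therefore $G$ is $F$-free and $\delta_{\hom}(F)\geq1/(2|V(T)|)$.
\end{proof}

\end{document}
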